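\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Rad}{Rad}

\title{Littlewood--Paley inequalities for arbitrary rectangles in UMD spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Fourier projections of a Banach space-valued function onto arbitrary disjoint axis-parallel rectangles. We prove that Journ\'e's Littlewood--Paley inequality in the plane holds, with the square function replaced by an $\ell^q$-sum for some finite $q$, if and only if the space is UMD. No lattice structure, property $(\alpha)$ or interpolation with a Hilbert space is assumed. In higher dimensions we obtain the inequality with a logarithmic loss, and its $\ell^r(L^p)$ version with no loss.
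\end{abstract}

\section{Introduction}

\subsection{Historical background}

A basic problem in Fourier analysis is to compare the size of a function with the sizes of its frequency pieces. For dyadic intervals this is Littlewood--Paley theory, which Bourgain \cite{Bo86} extended to functions with values in a UMD space. Arbitrary intervals are harder, since there is no distinguished frequency around which to apply the theory of singular integrals.

In what follows, $S_E$ is the Fourier multiplier with symbol $\one_E$, and a \emph{rectangle} in $\R^d$ is a product of $d$ bounded open intervals. The scalar problem was solved by Rubio de Francia for $d=1$ and by Journ\'e for $d\ge2$.

\begin{theorem}[\cite{RdF,Jo}]\label{thm:J}
Let $2\le p<\infty$. For each family $\mathcal R$ of disjoint rectangles in $\R^d$,
\[
\Big\|\Big(\sum_{R\in\mathcal R}|S_Rf|^2\Big)^{1/2}\Big\|_{L^p(\R^d)}\le C_{p,d}\|f\|_{L^p(\R^d)}.
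\]
\end{theorem}

Both proofs start from Plancherel's identity, which is available only for Hilbert space-valued functions. The version of the one-dimensional inequality with Rademacher sums is known for Banach lattices whose $2$-concavification is UMD \cite{PSX}. It forces type $2$, so it cannot hold in all UMD spaces. Deng, Lorist and Veraar considered $\ell^q$-sums instead, and applied them to multipliers of bounded $s$-variation. We quote the unweighted case.

\begin{theorem}[Theorem 1.2 and Subsection 1.3 in \cite{DLV}: the main tool]\label{thm:DLV}
Let $X=[Y,H]_\vartheta$, where $Y$ is UMD, $H$ is a Hilbert space and $0<\vartheta\le1$. Let $2/\vartheta<q<\infty$ and $q'<p<\infty$. For each family $\mathcal I$ of disjoint intervals,
\begin{equation}\label{eq:DLV}
\Big\|\Big(\sum_{I\in\mathcal I}\|S_Ig\|_X^q\Big)^{1/q}\Big\|_{L^p(\R)}\le C_{X,p,q}\|g\|_{L^p(\R;X)}.
\end{equation}
\end{theorem}

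Problem 1 in \cite{DLV} asks for a geometric description of the spaces that satisfy \eqref{eq:DLV} or its converse. A variant on the circle, with the $\ell^q$-sum outside the $L^p$-norm, was developed in \cite{DLV24}.

The proof of Theorem~\ref{thm:DLV} goes through a variational form of Carleson's theorem. Carleson-type theorems have recently been freed from the interpolation hypothesis. Chang, Jiao, Os\k{e}kowski and Wu \cite{CJOW} proved a variational estimate for Walsh series in every UMD space, and Di Plinio \cite{DP} proved Carleson's theorem for Fourier series in every UMD space. Di Plinio's paper contains the following packing estimate. We state the special case that we need, following the formulation in \cite[Section 3.1]{SS}.

Let $\D$ be the standard dyadic grid. Fix a Schwartz function $\phi$ with integral $1$ and spectrum in $(-1/2,1/2)$, and write $\phi_t=t^{-1}\phi(\cdot/t)$ and $g^\xi(x)=e^{-i\xi x}g(x)$. A pair $T=(I_T,\xi_T)\in\D\times\R$ is \emph{$\lambda$-heavy} for $g$ if $\|\phi_{|I_T|}*g^{\xi_T}(x)\|\ge\lambda$ for some $x\in I_T$. A set of pairs is \emph{strongly disjoint} if any two distinct members $T,T'$ with $|I_{T'}|\le|I_T|$ and $|\xi_T-\xi_{T'}|\le10/|I_{T'}|$ satisfy $I_{T'}\cap3I_T=\emptyset$.

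\begin{theorem}[Theorem B in \cite{DP}]\label{thm:DP}
Let $X$ be UMD. There exist $s,C<\infty$ such that, whenever $g:\R\to X$ satisfies $\|g\|\le\one_F$ and $\mathcal T$ is a strongly disjoint set of $\lambda$-heavy pairs,
\[
\sum_{T\in\mathcal T}|I_T|\le C\lambda^{-s}|F|.
\]
\end{theorem}

All these vector-valued results concern one frequency variable. The route through Carleson's theorem is closed for rectangles: by Fefferman's example \cite{Fe}, the maximal operator of rectangular partial sums is unbounded even for scalar functions. Iteration of \eqref{eq:DLV} handles products of two families of intervals, but the sides of a general disjoint family of rectangles may overlap arbitrarily. Moreover, the product Littlewood--Paley decomposition need not be unconditional in a UMD space, since this requires Pisier's property $(\alpha)$ (see \cite{HNVW2}). As far as we know, the question of which Banach spaces satisfy an $\ell^q$ form of Journ\'e's theorem has remained open.

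\subsection{Main results}

Our first result answers this question in the plane.

\begin{theorem}\label{thm:main}
Let $X$ be a complex UMD space and let $p_0>1$. There exists $q_0=q_0(X,p_0)<\infty$ such that for $p_0<p<\infty$, $q_0\le q<\infty$ and each family $\mathcal R$ of disjoint rectangles in $\R^2$,
\begin{equation}\label{eq:main}
\Big\|\Big(\sum_{R\in\mathcal R}\|S_Rf\|_X^q\Big)^{1/q}\Big\|_{L^p(\R^2)}\le C_{X,p,q}\|f\|_{L^p(\R^2;X)}.
\end{equation}
Conversely, if \eqref{eq:main} holds on $L^p(\R^2)\otimes X$ for some $p,q\in(1,\infty)$ and all such families, then $X$ is UMD.
\end{theorem}

Applying the theorem to $X^*$ and taking adjoints gives the converse inequality.

\begin{corollary}
Let $X$ be UMD and $1<p<\infty$. There exists $r>1$ such that for each finite family $\mathcal R$ of disjoint rectangles in $\R^2$,
\[
\Big\|\sum_{R\in\mathcal R}S_Rf_R\Big\|_{L^p(\R^2;X)}\le C_{X,p}\Big\|\Big(\sum_{R\in\mathcal R}\|f_R\|_X^r\Big)^{1/r}\Big\|_{L^p(\R^2)}.
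\]
\end{corollary}

\begin{remark}
The proof has two main ideas.
\begin{enumerate}
\item On each horizontal and each vertical line, Theorem~\ref{thm:DP} limits the number of disjoint frequency intervals that are active at a point. A dense set of rows of a spatial rectangle always crosses a dense set of columns. At the crossing points, the two one-dimensional bounds multiply.
\item The spatial rectangles with few active rows must be shown to contribute little in total, although they may occur at arbitrarily many scales. Proposition~\ref{prop:low} does this without property $(\alpha)$.
\end{enumerate}
Sorting spatial rectangles by their intersections with level sets is a standard device of product theory \cite{CF,MPTT}. The greedy selection in Section~\ref{sec:one} is the usual one from time-frequency analysis \cite{LT}.
\end{remark}

We also obtain estimates in every dimension.

\begin{theorem}\label{thm:high}
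Let $X$ be UMD and $d\ge2$.
\begin{enumerate}[(a)]
\item There exists $q_1=q_1(X)<\infty$ such that for $q_1\le q<\infty$ and each family $\mathcal R$ of $N$ disjoint rectangles in $\R^d$,
\[
\sum_{R\in\mathcal R}\|S_Rf\|_{L^q(\R^d;X)}^q\le C_{X,q,d}(\log 2N)^{d-2}\|f\|_{L^q(\R^d;X)}^q.
\]
\item For each $1<p<\infty$ there exists $r=r(X,p)<\infty$ such that for each family $\mathcal R$ of disjoint rectangles in $\R^d$,
\[
\Big(\sum_{R\in\mathcal R}\|S_Rf\|_{L^p(\R^d;X)}^r\Big)^{1/r}\le C_{X,p,d}\|f\|_{L^p(\R^d;X)}.
\]
\end{enumerate}
\end{theorem}

Item (b) and H\"older's inequality give a multiplier theorem.

\begin{corollary}
Let $X$, $p$, $r$ and $\mathcal R$ be as in Theorem~\ref{thm:high}(b), let $Y$ be a Banach space, and let $m_R\in\mathcal L(X,Y)$. Then $\sum_R\one_Rm_R$ is a Fourier multiplier from $L^p(\R^d;X)$ to $L^p(\R^d;Y)$ of norm at most $C_{X,p,d}(\sum_R\|m_R\|^{r'})^{1/r'}$.
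\end{corollary}

\begin{remark}
We do not determine the best exponent $q$ in \eqref{eq:main}. We also do not know whether the logarithm in Theorem~\ref{thm:high}(a) can be removed for $d\ge3$. The crossing argument does not extend, because three dense sets of lines in three coordinate directions need not have a common point.
\end{remark}

Section~\ref{sec:prelim} collects notation and tools. Section~\ref{sec:one} contains the analysis on a single line. Theorems~\ref{thm:main} and~\ref{thm:high} are proved in Sections~\ref{sec:two} and~\ref{sec:high}, respectively. Two auxiliary estimates are proved in the Appendix.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

From now on $X$ is a complex UMD space, unless stated otherwise. Constants may depend on $X$, and any other dependence is shown by a subscript. In particular, the exponent in an expression $L^C$ never depends on an integrability exponent. The letters $L,M,M'$ denote elements of $\{1,2,4,\dots\}$.

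For an interval $K$, we denote its centre by $c(K)$, its concentric dilate by $tK$, and its Haar function by $h_K$. We write $\langle g,\psi\rangle=\int g\psi$, $\langle g\rangle_K=|K|^{-1}\int_Kg$ and $E_Kg=\one_K\langle g\rangle_K$. We fix three dyadic grids $\D^\alpha$, $\alpha=1,2,3$, such that every interval lies in an interval of one of these grids that is at most six times as long. The strong maximal operator on $\R^2$ is denoted by $\mathcal M$. By iteration of the Fefferman--Stein inequality, it is bounded on $L^p(\R^2;\ell^2)$ for $1<p<\infty$.

The symbols $\e_i,\e'_j$ denote independent random signs, and
\[
\|(y_i)\|_{\Rad}=\Big(\mathbb E\Big\|\sum_i\e_iy_i\Big\|^2\Big)^{1/2}
\]
is the norm of the space $\Rad(Y)$. For an infinite family we take the supremum over finite subfamilies. The $L^p$-norm of a random sum includes the expectation. We use the Kahane--Khintchine inequality and the contraction principle without comment.

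We often use the following observation. If, for each $i$, the functions $(g_{ij})_j$ have disjoint supports, then $\sum\e_ig_{ij}$ and $\sum\e_{ij}g_{ij}$ have the same distribution at each point.

\subsection{UMD spaces}

\begin{proposition}[see \cite{HNVW1,HNVW2}]\label{prop:umd}
Let $Y$ be UMD and $1<p,q<\infty$.
\begin{enumerate}[(a)]
\item The spaces $Y^*$, $L^p(Y)$, $\ell^q(Y)$ and $\Rad(Y)$ are UMD. The space $Y$ has finite cotype, and $\Rad(Y)^*=\Rad(Y^*)$ with equivalent norms.
\item The Haar decomposition of $L^p(\R;Y)$ is unconditional. For intervals $K_i$ in one dyadic grid, repetitions allowed, Stein's inequality holds:
\[
\Big\|\sum\e_iE_{K_i}g_i\Big\|_p\le C_{Y,p}\Big\|\sum\e_ig_i\Big\|_p.
\]
\item The Riesz projection is bounded on $L^p(\R;Y)$. Moreover, $\|g\|_p$ is equivalent to $\|\sum_H\e_HS_Hg\|_p$, where $H$ runs over the intervals $\pm[2^j,2^{j+1})$.
\item The triangular contraction property \cite{KW} holds:
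\[
\mathbb E\Big\|\sum_{j\le i}\e_i\e_j'y_{ij}\Big\|^2\le C_Y\,\mathbb E\Big\|\sum_{i,j}\e_i\e_j'y_{ij}\Big\|^2.
\]
\end{enumerate}
\end{proposition}

If $K\supset LQ$ and $|K|\le6L|Q|$, then $\one_{LQ}\le6L\,E_K\one_Q$. Stein's inequality in the three grids therefore gives
\begin{equation}\label{eq:dilate}
\Big\|\sum\e_i\one_{LQ_i}y_i\Big\|_p\le C_pL\Big\|\sum\e_i\one_{Q_i}y_i\Big\|_p,\qquad y_i\in X.
\end{equation}

An \emph{array} is a family $z=(z_{Q,Q'})_{Q,Q'\in\D}$ in $X$ whose nonzero entries involve only finitely many lengths. Its square function is
\[
\Sigma z(x,y)=\Big(\mathbb E\Big\|\sum_{Q\ni x,\ Q'\ni y}\e_Q\e'_{Q'}z_{Q,Q'}\Big\|^2\Big)^{1/2}.
\]
A set $\mathcal E\subset\D\times\D$ is \emph{monotone} if it is stable under replacing the first interval by a dyadic subinterval, or if it has this property for the second interval.

\begin{lemma}\label{lem:tri}
If $\mathcal E$ is an intersection of at most six sets, each of which is monotone or has monotone complement, then $\Sigma(\one_{\mathcal E}z)\le C\,\Sigma z$ pointwise.
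\end{lemma}

\begin{proof}
It suffices to treat one set that is monotone in the first interval. Fix $(x,y)$. The intervals $Q\ni x$ form a chain, and for each $Q'\ni y$ the set $\mathcal E$ selects a terminal segment of this chain. After reordering the columns $Q'$ and inserting zero rows and columns, this is a triangular truncation. Now apply Proposition~\ref{prop:umd}(d).
\end{proof}

The next lemma is a localized relative of an estimate of Hyt\"onen and Veraar \cite{HV} for spaces of finite cotype. Its proof is in Appendix~\ref{app:small}.

\begin{lemma}\label{lem:small}
Let $Y$ be UMD and $1<p<\infty$. There exists $\theta(Y,p)>0$ with the following property. If the intervals $K_i$ belong to one dyadic grid, $A_i\subset K_i$ and $|A_i|\le\delta|K_i|$, then for all $y_i\in Y$,
\[
\Big\|\sum\e_i\one_{A_i}y_i\Big\|_p\le C_{Y,p}\,\delta^{\theta(Y,p)}\Big\|\sum\e_i\one_{K_i}y_i\Big\|_p.
\]
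For $p\le2$ one may take $\theta(Y,p)=\theta(Y,2)$.
\end{lemma}

We fix $\theta:=\min\{\theta(X^*,2),1/2\}$ for the rest of the paper. Let $p\ge2$, $\delta\le1$, and let $A_i\subset K_i$ be as in the lemma. By the lemma and Stein's inequality, the map $(g_i^*)\mapsto(\one_{A_i}E_{K_i}g_i^*)$ has norm at most $C_p\delta^\theta$ on $L^{p'}(\R;\Rad(X^*))$. Duality gives
\begin{equation}\label{eq:smalldual}
\Big\|\sum\e_iE_{K_i}(\one_{A_i}g_i)\Big\|_{L^p(X)}\le C_p\delta^\theta\Big\|\sum\e_ig_i\Big\|_{L^p(X)},\qquad2\le p<\infty.
\end{equation}
It is essential below that $\theta$ does not depend on $p$.

\subsection{Molecules and wave packets}

\subsubsection{Molecules}

\begin{definition}
A family $(\psi_Q)_{Q\in\D}$ of $C^1$ functions is a \emph{system of molecules} if $\int\psi_Q=0$ and
\[
|\psi_Q(x)|+|Q||\psi_Q'(x)|\le|Q|^{-1}\big(1+|x-c(Q)|/|Q|\big)^{-10}.
\]
\end{definition}

The following decomposition is proved in Appendix~\ref{app:mol}.

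\begin{proposition}\label{prop:mol}
For each $L$, a system of molecules can be written as
\[
\psi_Q=\sum_{\alpha=1}^3\psi_Q^{\alpha,L}+r_Q^L,\qquad r_Q^1=\psi_Q,
\]
so that the following hold.
\begin{enumerate}[(a)]
\item The function $\psi_Q^{\alpha,L}$ is a linear combination of Haar functions $h_H$ with $H\in\D^\alpha$, $H\subset LQ$ and $|H|\ge|Q|/L$.
\item If $Y$ is UMD and $1<p<\infty$, then
\[
\Big\|\sum_Q\e_Q\one_Q\langle g,\psi_Q^{\alpha,L}\rangle\Big\|_p+L\Big\|\sum_Q\e_Q\one_Q\langle g,r_Q^L\rangle\Big\|_p\le C_{Y,p}\|g\|_{L^p(\R;Y)}.
\]
\item For $1<q<\infty$, item (b) holds in $L^p(\R;\ell^q(Y))$ even if a different system of molecules is used in each coordinate.
\end{enumerate}
\end{proposition}

If $g:\R\to X$ satisfies $\|g\|_\infty\le1$ and $K\in\D$, then
\begin{equation}\label{eq:carl}
\Big\|\sum_{Q\subset K}\e_Q\one_Q\langle g,r_Q^L\rangle\Big\|_p\le C_pL^{-1+1/p}|K|^{1/p}.
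\end{equation}
Indeed, write $g=g\one_{LK}+\sum_{M\ge L}g\one_{2MK\setminus MK}$. Against the term with index $M$ we may replace $r_Q^L$ by $r_Q^M$, since their difference is supported in $MQ\subset MK$. Item (b) then gives the bound $C_p\sum_{M\ge L}M^{-1}(M|K|)^{1/p}$.

\subsubsection{Wave packets and rays}

A function $\chi$ is \emph{admissible} if it is smooth, supported in $[-1,1]$, and $\|\chi\|_{C^{10}}\le1$. For $\omega\in\D$, let $T_\omega^\chi$ be the multiplier that sends $e^{i\xi x}$ to $\chi((\xi-c(\omega))/|\omega|)e^{i\xi x}$. For $Q\in\D$ with $|Q||\omega|=1$, define the wave packet $\varphi_{Q,\omega}$ by
\[
\langle g,\varphi_{Q,\omega}\rangle=T^\chi_\omega g(c(Q)).
\]
Then $\|\varphi_{Q,\omega}\|_1\le C$. The explicit form of the kernel shows that, for $\Lambda\ge1$,
\begin{equation}\label{eq:ismol}
\xi\notin3\omega,\quad|\xi-c(\omega)|\le\Lambda|\omega|
\quad\Longrightarrow\quad
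(C\Lambda)^{-1}e^{i\xi x}\varphi_{Q,\omega}(x)\ \text{ is a molecule for }Q.
\end{equation}

\begin{definition}
A \emph{ray} of an open interval $I$ is a finite set $W\subset\D$ of intervals with distinct lengths, together with an endpoint $a$ of $I$, such that $5\omega\subset I$ and $|c(\omega)-a|\le9|\omega|$ for each $\omega\in W$. We call $a$ the \emph{base} of $W$. We set $\varphi_Q^W=\varphi_{Q,\omega}$ if some $\omega\in W$ has $|Q||\omega|=1$, and $\varphi_Q^W=0$ otherwise.
\end{definition}

By \eqref{eq:ismol}, the functions $\psi_Q=e^{iax}\varphi_Q^W$ form a system of molecules up to an absolute factor, and $\langle g,\varphi_Q^W\rangle=\langle g^a,\psi_Q\rangle$.

Fix $\chi_0\in C_c^\infty(-1,1)$ with $\chi_0=1$ on $[-1/2,1/2]$, and write $T_\omega=T_\omega^{\chi_0}$. For $\tau>0$, set $I^\tau=\{\xi\in I:\operatorname{dist}(\xi,\partial I)\ge\tau\}$.

\begin{lemma}\label{lem:red}
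Given $\tau>0$, each bounded open interval $I$ has ten rays $W_1(I),\dots,W_{10}(I)$ such that, for each UMD space $Y$, $1<p,q<\infty$, and finitely many intervals $I_i$,
\[
\|(S_{I_i^\tau}g_i)_i\|_{L^p(\ell^q(Y))}\le C_{Y,p,q}\sum_{k=1}^{10}\Big\|\Big(\sum_{\omega\in W_k(I_i)}\e_\omega T_\omega g_i\Big)_i\Big\|_{L^p(\ell^q(Y))}.
\]
\end{lemma}

\begin{proof}
Let $I=(a,b)$. We treat the left half of $I^\tau$; the right half is symmetric. Let $H_j$ be the intersection of this half with $a+[2^j,2^{j+1})$. Only finitely many $H_j$ are nonempty. Each meets at most five intervals $\omega\in\D$ of length $2^{j-2}$, and these satisfy $5\omega\subset I$ and $|c(\omega)-a|\le9|\omega|$. Distribute them among five rays.

Modulate the $i$th coordinate by the left endpoint of $I_i$ and apply Proposition~\ref{prop:umd}(c) in $\ell^q(Y)$. This bounds the contribution of the left halves by five random sums of the functions
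\[
S_{H_j\cap\omega}\,g_i=S_{H_j\cap\omega}T_\omega g_i.
\]
A diagonal operator whose entries are projections onto intervals is bounded on $L^p(\R;\ell^q(\Rad(Y)))$. Indeed, it is a difference of two Riesz projections conjugated by diagonal modulations. Hence the projections $S_{H_j\cap\omega}$ may be removed.
\end{proof}

\section{One frequency variable}\label{sec:one}

In this section we fix an admissible $\chi$ and a function $g:\R\to X$ with $\|g\|\le\one_F$, where $|F|<\infty$. For each ray we identify the spatial intervals on which it is active at level $1/L$. The remaining intervals contribute little, and few rays of disjoint frequency intervals are active at one point.

\begin{proposition}\label{prop:one}
For each $L\ge8$ and each ray $W$ there is a family $\mathcal G_L(W;g)\subset\D$ with the following properties. It is stable under passing to dyadic subintervals, it increases with $L$, and it is empty if $L=8$ or $g=0$. Moreover:
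\begin{enumerate}[(a)]
\item For each $K\in\D$ and $2\le p<\infty$,
\[
\Big\|\sum_{Q\subset K,\ Q\notin\mathcal G_L(W;g)}\e_Q\one_Q\langle g,\varphi_Q^W\rangle\Big\|_p\le C_pL^{-1/2}|K|^{1/p}.
\]
\item Set $G_L(W;g)=\bigcup_{Q\in\mathcal G_L(W;g)}LQ$. There is a function $N_L^g$ with
\[
\|N_L^g\|_m\le C_mL^C|F|^{1/m},\qquad m=1,2,\dots,
\]
such that $\sum_i\one_{G_L(W_i;g)}\le N_L^g$ whenever the $W_i$ are rays of pairwise disjoint intervals $I_i$.
\end{enumerate}
\end{proposition}

We first extract a list of frequencies from Theorem~\ref{thm:DP}. For $a\in\R$, let $\mathcal P_L(a)$ be the set of $Q\in\D$ for which some interval $K$, not necessarily dyadic, satisfies
\begin{equation}\label{eq:P}
\|\langle g^a\rangle_K\|>1/L,\qquad|K|\ge|Q|/(2L),\qquad3K\cap LQ\neq\emptyset.
\end{equation}
This set increases with $L$.

\begin{lemma}\label{lem:tops}
There are a countable set $\mathcal T\subset\D\times\R$ and a number $\Lambda=CL^3$ such that:
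\begin{enumerate}[(a)]
\item for each $a\in\R$ and $Q\in\mathcal P_L(a)$, some $T\in\mathcal T$ satisfies $LQ\subset\Lambda I_T$ and $|a-\xi_T|\le(\Lambda-9)/|Q|$;
\item $\|\sum_{T\in\mathcal T}\one_{\Lambda I_T}\|_m\le C_mL^C|F|^{1/m}$ for $m=1,2,\dots$
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the $1/(2L)$-heavy pairs. Their lengths are bounded above, since $g$ is integrable. Run through the lengths in decreasing order, and at each length add pairs for as long as strong disjointness can be kept. By Theorem~\ref{thm:DP}, each stage is finite. Let $\mathcal T$ be the resulting set. Then $\sum_T|I_T|\le CL^s|F|$, and for each $1/(2L)$-heavy pair $(H,a)$ there is $T\in\mathcal T$ with
\begin{equation}\label{eq:greedy}
|I_T|\ge|H|,\qquad H\cap3I_T\ne\emptyset,\qquad|a-\xi_T|\le10/|H|.
\end{equation}

(a) Let $K$ satisfy \eqref{eq:P}. Since $\|g\|_\infty\le1$,
\[
\Big\|\int_K(g^a-\phi_t*g^a)\Big\|\le2\int|z||\phi_t(z)|\,dz=Ct.
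\]
Choose a dyadic number $t$, comparable to $|K|/L$, for which the right-hand side is at most $|K|/(2L)$. Then $\|\phi_t*g^a(x)\|\ge1/(2L)$ at some $x\in K$. Apply \eqref{eq:greedy} to the interval $H\in\D$ of length $t$ that contains $x$. We obtain
\[
|K|\le CL|I_T|,\qquad|Q|\le CL^2|I_T|,\qquad|a-\xi_T|\le CL^2/|Q|.
\]
As $3K$ meets both $LQ$ and $H$, item (a) follows.

(b) Let $K\in\D$. By the decay of $\phi$, each $T\in\mathcal T$ with $I_T\subset K$ is $1/(4L)$-heavy for $g\one_{CLK}$, provided that $C$ is large. Theorem~\ref{thm:DP} gives
\[
\sum_{I_T\subset K}|I_T|\le B|K|,\qquad B=CL^{s+1}.
\]
Expanding the $m$th power and ordering the intervals by inclusion, we get
\[
\int\Big(\sum_T\one_{I_T}\Big)^m\le m!\,B^{m-1}\sum_T|I_T|.
\]
Replacing $I_T$ by $\Lambda I_T$ multiplies the $L^m$-norm by at most $C_m\Lambda$, by duality with the Hardy--Littlewood maximal inequality.
\end{proof}

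\begin{proof}[Proof of Proposition~\ref{prop:one}]
For $L=8$ take the empty family. Item (a) is then \eqref{eq:carl} with $L=1$.

Now let $L\ge16$, let $a$ be the base of $W$, and write $z_Q=\langle g,\varphi_Q^W\rangle=\langle g^a,\psi_Q\rangle$. Define
\[
\mathcal G_L(W;g)=\Big\{Q\in\D:\big\|(z_H)_{H\supset Q,\ H\in\mathcal P_L(a)}\big\|_{\Rad}>1/L\Big\}.
\]
The stated monotonicity properties follow from the contraction principle.

\medskip
\noindent\textbf{Step 1: proof of (a).} Consider first the intervals $Q\in\mathcal P_L(a)\setminus\mathcal G_L(W;g)$. At a given point, take the smallest one that contains the point and has $z_Q\ne0$. The definition of $\mathcal G_L$ shows that the corresponding $\Rad$-norm is at most $1/L$. These intervals therefore contribute at most $C_pL^{-1}|K|^{1/p}$.

To treat the intervals outside $\mathcal P_L(a)$, fix $\alpha$. Let $\mathcal V$ be the set of maximal intervals of $\D^\alpha$ that have a child $K'$ with $\|\langle g^a\rangle_{K'}\|>1/L$. Let $g_\alpha$ equal $\langle g^a\rangle_V$ on each $V\in\mathcal V$, and $g^a$ elsewhere. Maximality and Lebesgue differentiation give $\|g_\alpha\|_\infty\le1/L$. The functions $g_\alpha$ and $g^a$ have the same Haar coefficient at each $H\in\D^\alpha$ that lies in no member of $\mathcal V$.

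Suppose that $H\subset LQ$, $|H|\ge|Q|/L$ and $H\subset V\in\mathcal V$. The child $K'$ of $V$ then satisfies \eqref{eq:P}, so $Q\in\mathcal P_L(a)$. Hence, by Proposition~\ref{prop:mol}(a), each $Q\subset K$ outside $\mathcal P_L(a)$ satisfies
\[
z_Q=\sum_\alpha\langle g_\alpha\one_{LK},\psi_Q^{\alpha,L}\rangle+\langle g^a,r_Q^L\rangle.
\]
By Proposition~\ref{prop:mol}(b) and \eqref{eq:carl}, these intervals contribute at most $C_pL^{-1+1/p}|K|^{1/p}$. This proves (a), since $p\ge2$.

\medskip
\noindent\textbf{Step 2: a majorant independent of the rays.} Let $\mathcal T$ and $\Lambda$ be as in Lemma~\ref{lem:tops}. For $T\in\mathcal T$, let $\sigma_T(x)$ be the $\Rad$-norm of the family $\one_{LQ}(x)\langle g,\varphi_{Q,\omega}\rangle$, indexed by all $(Q,\omega)$ with
\[
|Q||\omega|=1,\qquad LQ\subset\Lambda I_T,\qquad\xi_T\notin3\omega,\qquad|\xi_T-c(\omega)|\le\Lambda|\omega|.
\]
Split these indices into at most $C\Lambda$ classes, each with at most one $\omega$ of each length. To each class apply \eqref{eq:dilate}, \eqref{eq:ismol}, and \eqref{eq:carl} with $L=1$ on the maximal dyadic subintervals of $\Lambda I_T$. This gives
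\[
\|\sigma_T\|_m\le C_m\Lambda^3(\Lambda|I_T|)^{1/m},\qquad m\ge2.
\]
Put $\beta_T=\sigma_T+L\one_{\Lambda I_T}$ and $\Phi=\sum_T\beta_T$. As $\beta_T$ is supported in $\Lambda I_T$,
\[
\Phi^m\le\Big(\sum_T\one_{\Lambda I_T}\Big)^m\sup_T\beta_T^m\le\Big(\sum_T\one_{\Lambda I_T}\Big)^{2m}+\sum_T\beta_T^{2m}.
\]
Lemma~\ref{lem:tops}(b) now yields $\|\Phi\|_m\le C_mL^C|F|^{1/m}$ for each integer $m\ge1$.

\medskip
\noindent\textbf{Step 3: proof of (b).} Let $W_1,\dots,W_n$ be rays of disjoint intervals $I_i$, with bases $a_i$. Suppose that $x\in G_L(W_i;g)$ for each $i$. Let $\gamma_i$ be the family $\one_{LQ}(x)\langle g,\varphi_{Q,\omega}\rangle$, indexed by $\omega\in W_i$ and $Q\in\mathcal P_L(a_i)$ with $|Q||\omega|=1$. Since $Q\subset H$ implies $LQ\subset LH$, we have $\|\gamma_i\|_{\Rad}>1/L$. The index sets are disjoint. If the integer $s_1\ge2$ is a cotype of $\Rad(X)$, it follows that
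\[
n\le CL^{s_1}\|(\gamma_1,\dots,\gamma_n)\|_{\Rad}^{s_1}.
\]

Assign each index $(Q,\omega)$ to a pair $T$ given by Lemma~\ref{lem:tops}(a). The indices assigned to $T$ with $\xi_T\notin3\omega$ contribute at most $\sigma_T(x)$. If $\omega\in W_i$ and $\xi_T\in3\omega$, then $\xi_T\in I_i$ and $|\omega|\le|\xi_T-a_i|\le11|\omega|$. This determines $i$ and leaves at most four choices of $\omega$. For each of them, at most $L+1$ intervals $Q$ satisfy $x\in LQ$. These indices contribute at most $CL\one_{\Lambda I_T}(x)$.

Thus $\|(\gamma_1,\dots,\gamma_n)\|_{\Rad}\le C\Phi(x)$, and we may take $N_L^g=C(L\Phi)^{s_1}$.
\end{proof}

\section{Two frequency variables}\label{sec:two}

Let $\mathcal R$ be a finite family of disjoint rectangles $R=I_R\times J_R$. For each $R$, choose a ray $W_R$ of $I_R$ and a ray $W'_R$ of $J_R$. Fix two admissible functions, one for the wave packets in each variable. For $f:\R^2\to X$, define the array
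\[
z^R_{Q,Q'}=\big\langle f,\varphi_Q^{W_R}\otimes\varphi_{Q'}^{W_R'}\big\rangle.
\]
A \emph{step function} is a finite sum of vector multiples of indicators of dyadic squares. Such a function has only finitely many different horizontal and vertical sections, so all the objects built from these sections below are measurable.

\begin{theorem}\label{thm:model}
Let $p_0>1$. There exists $q_0=q_0(X,p_0)$ such that for $p_0\le p<\infty$, $q_0\le q<\infty$ and each step function $f$ with $\|f\|\le\one_F$,
\[
\big\|(\Sigma z^R)_{R\in\mathcal R}\big\|_{L^p(\R^2;\ell^q)}\le C_{p,q}|F|^{1/p}.
\]
\end{theorem}

The proof needs three propositions. The first says that the Haar coefficients of $\one_Sg$ on intervals where $S$ has low density can be reproduced by a small function. The point is that the estimate is uniform in random sums, with a different set $S$ in each term.

\begin{proposition}\label{prop:low}
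Fix a grid $\D^\alpha$ and $0<\delta\le1/8$. To each set $S\subset\R$ of finite measure one can associate a linear operator $\Pi_S$ such that, for $2\le p<\infty$ and $g,g_i\in L^p(\R;X)$:
\begin{enumerate}[(a)]
\item $\langle\Pi_Sg,h_H\rangle=\langle\one_Sg,h_H\rangle$ whenever $H\in\D^\alpha$ and $|S\cap H|\le\delta|H|$;
\item $\|\sum\e_i\Pi_{S_i}g_i\|_p\le C_p\delta^\theta\|\sum\e_ig_i\|_p$ for arbitrary sets $S_i$ of finite measure.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1: construction.} Write $\rho(K)=|S\cap K|/|K|$ for $K\in\D^\alpha$. Let $\mathcal U_1$ be the set of maximal intervals with $\rho>4\delta$. Recursively, let $\mathcal V_j$ consist of the maximal intervals with $\rho\le\delta$ inside members of $\mathcal U_j$. Let $\mathcal U_{j+1}$ consist of the maximal intervals with $\rho>4\delta$ inside members of $\mathcal V_j$.

All these intervals have $\rho\le8\delta$. The members of $\mathcal U_{j+1}$ cover at most a quarter of each $V\in\mathcal V_j$. Put $D_j=\bigcup\mathcal U_j$ and $Z_j=D_j\setminus D_{j+1}$. Each $K\in\mathcal U_j\cup\mathcal V_j$ is partitioned, up to a null set, by the sets $K\cap Z_{j+n}$ with $n\ge0$, and
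\begin{equation}\label{eq:sparse}
|K\cap Z_{j+n}|\le4^{-n}|K|,\qquad|K\cap S\cap Z_{j+n}|\le8\delta\,4^{-n}|K|.
\end{equation}
Define
\[
\Pi_Sg=\sum_{j\ge1}\sum_{U\in\mathcal U_j}E_U(\one_Sg)-\sum_{j\ge1}\sum_{V\in\mathcal V_j}E_V(\one_Sg).
\]

\medskip
\noindent\textbf{Step 2: proof of (b).} The two sums are treated in the same way. Write the first one as
\[
\sum_{n,n'\ge0}\ \sum_j\sum_{K\in\mathcal U_j}\one_{K\cap Z_{j+n'}}E_K(\one_{K\cap S\cap Z_{j+n}}g).
\]
Fix $n,n'$ and consider the resulting random sum for the sets $S_i$. Denote the outer and inner sets by $A_{ijK}$ and $B_{ijK}$. For fixed $i$, the sets $A_{ijK}$ are pairwise disjoint, and so are the sets $B_{ijK}$. By \eqref{eq:sparse}, Lemma~\ref{lem:small} and \eqref{eq:smalldual},
\begin{align*}
\Big\|\sum_{i,j,K}\e_i\one_{A_{ijK}}E_K(\one_{B_{ijK}}g_i)\Big\|_p
&=\Big\|\sum_{i,j,K}\e_{ijK}\one_{A_{ijK}}E_K(\one_{B_{ijK}}g_i)\Big\|_p\\
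&\le C_p4^{-n'\theta(X,p)}\Big\|\sum_{i,j,K}\e_{ijK}E_K(\one_{B_{ijK}}g_i)\Big\|_p\\
&\le C_p4^{-n'\theta(X,p)}(\delta4^{-n})^\theta\Big\|\sum_{i,j,K}\e_{ijK}\one_{B_{ijK}}g_i\Big\|_p\\
&\le C_p4^{-n'\theta(X,p)}(\delta4^{-n})^\theta\Big\|\sum_i\e_ig_i\Big\|_p.
\end{align*}
Summing over $n,n'$ proves (b). The same estimate for the scalar function $\|g\|$ shows that the sums defining $\Pi_Sg$ converge unconditionally in $L^p$.

\medskip
\noindent\textbf{Step 3: proof of (a).} Put $b=\one_Sg$. Since $4\delta<1$, the function $b$ vanishes almost everywhere outside $D_1$, and on $V\setminus D_{j+1}$ for $V\in\mathcal V_j$. Hence $\sum_{U\in\mathcal U_1}E_Ub$ is the part of the Haar expansion of $b$ on the intervals contained in no member of $\mathcal U_1$. Likewise, for $V\in\mathcal V_j$,
\[
\sum_{U\in\mathcal U_{j+1},\,U\subset V}E_Ub-E_Vb
\]
is the part on the intervals $H\subset V$ contained in no member of $\mathcal U_{j+1}$. These functions add up to $\Pi_Sg$. The corresponding collections of intervals are disjoint, and each $H$ with $\rho(H)\le\delta$ belongs to one of them.
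\end{proof}

We now fix $R$ and apply Proposition~\ref{prop:one} to the sections of $f$. For $L\ge8$, the active rows over $Q$ and the active columns over $Q'$ are
\[
S_Q=\{y:Q\in\mathcal G_L(W_R;f(\cdot,y))\},\qquad
S'_{Q'}=\{x:Q'\in\mathcal G_L(W'_R;f(x,\cdot))\}.
\]
These sets have finite measure. Define
\begin{align*}
\mathcal A_L&=\{(Q,Q'):|S_Q\cap LQ'|>L^{-2}|Q'|\},\\
\mathcal B_L&=\{(Q,Q'):|S'_{Q'}\cap LQ|>L^{-2}|Q|\},
\end{align*}
and $\mathcal C_L(R)=\mathcal A_L\cap\mathcal B_L$. The set $\mathcal A_L$ is monotone in the first interval, and $\mathcal B_L$ in the second. Both increase with $L$ and are empty for $L=8$.

\begin{proposition}\label{prop:size}
Let $\Omega\subset\R^2$ have finite measure, and let $\mathcal E$ be the set of $(Q,Q')\notin\mathcal A_L$ with $Q\times Q'\subset\Omega$. Then
\[
\|\Sigma(\one_{\mathcal E}z^R)\|_p\le C_pL^{-\theta+1/p}|\Omega|^{1/p},\qquad2\le p<\infty.
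\]
The same holds with $\mathcal B_L$ in place of $\mathcal A_L$.
\end{proposition}

\begin{proof}
By symmetry we only consider $\mathcal A_L$. Let $a'$ be the base of $W_R'$, and set
\[
\psi_{Q'}(y)=e^{ia'y}\varphi_{Q'}^{W_R'}(y),\qquad u_Q(y)=e^{-ia'y}\langle f(\cdot,y),\varphi_Q^{W_R}\rangle.
\]
Then $z^R_{Q,Q'}=\langle u_Q,\psi_{Q'}\rangle$. Let $Y_Q^M$ be the union of the intervals $MQ'$ with $Q\times Q'\subset\Omega$, and put $u_Q^M=\one_{Y_Q^M}u_Q$.

The set $\bigcup_QQ\times Y_Q^M$ has measure at most $CM|\Omega|$, by the maximal inequality on vertical lines. For fixed $y$, apply Proposition~\ref{prop:one}(a), at the levels $8$ and $L$, on each maximal interval $Q$ with $y\in Y_Q^M$. Integration in $y$ gives
\begin{align}
\Big\|\sum_Q\e_Q\one_Q(x)u_Q^M(y)\Big\|_{L^p(\R^2)}&\le C_p(M|\Omega|)^{1/p},\label{eq:u1}\\
\Big\|\sum_Q\e_Q\one_Q(x)\one_{S_Q^c}(y)u_Q^L(y)\Big\|_{L^p(\R^2)}&\le C_pL^{-1/2}(L|\Omega|)^{1/p}.\label{eq:u2}
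\end{align}

Let $(Q,Q')\in\mathcal E$. The set $S_Q$ has density at most $1/L$ in each interval $H\subset LQ'$ with $|H|\ge|Q'|/L$. Also, $u_Q^{2M}-u_Q^M$ vanishes on $MQ'$. Let $\Pi^\alpha_S$ be the operators of Proposition~\ref{prop:low} for the grid $\D^\alpha$ and $\delta=1/L$. By Propositions~\ref{prop:mol}(a) and~\ref{prop:low}(a),
\begin{equation}\label{eq:four}
\begin{split}
z^R_{Q,Q'}={}&\langle\one_{S_Q^c}u_Q^L,\psi_{Q'}\rangle
+\sum_\alpha\langle\Pi^\alpha_{S_Q}u_Q^L,\psi_{Q'}^{\alpha,L}\rangle\\
&+\langle\one_{S_Q}u_Q^L,r_{Q'}^L\rangle
+\sum_{M\ge L}\langle u_Q^{2M}-u_Q^M,r_{Q'}^M\rangle.
\end{split}
\end{equation}

Each term on the right defines an array on all of $\D\times\D$. By Lemma~\ref{lem:tri}, it suffices to estimate these full arrays. Fix $x$ and the signs $\e_Q$, apply Proposition~\ref{prop:mol}(b) in the variable $y$, and then integrate. The four terms in \eqref{eq:four} have the following bounds.
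\begin{itemize}
\item The first contributes at most $C_pL^{-1/2}(L|\Omega|)^{1/p}$, by \eqref{eq:u2}.
\item The second contributes at most $C_pL^{-\theta}(L|\Omega|)^{1/p}$. Here we apply Proposition~\ref{prop:low}(b) for each fixed $x$, with the index running over $Q\ni x$, and then \eqref{eq:u1}.
\item The third and the fourth contribute at most $C_p\sum_{M\ge L}M^{-1}(M|\Omega|)^{1/p}$, by \eqref{eq:u1}.
\end{itemize}
Since $\theta\le1/2$, the result follows.
\end{proof}

The last proposition is the only place where the disjointness of the rectangles is used.

\begin{proposition}\label{prop:cross}
There are sets $E_L(R)\subset\R^2$ such that:
\begin{enumerate}[(a)]
\item $\|\sum_{R\in\mathcal R}\one_{E_L(R)}\|_m\le C_mL^C|F|^{1/m}$ for $m=1,2,\dots$;
\item if $(Q,Q')\in\mathcal C_L(R)$, then $\mathcal M\one_{E_L(R)}\ge(L^6MM')^{-1}$ on $MQ\times M'Q'$, for all $M,M'$.
\end{enumerate}
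\end{proposition}

\begin{proof}
Let
\[
E_L(R)=\big\{(x,y):x\in G_L(W_R;f(\cdot,y))\ \text{ and }\ y\in G_L(W_R';f(x,\cdot))\big\}.
\]

(a) Fix $(x,y)$ and consider the rectangles $R$ with $(x,y)\in E_L(R)$. By Proposition~\ref{prop:one}(b), at most $N_1(x,y):=N_L^{f(\cdot,y)}(x)$ of them have pairwise disjoint sides $I_R$. For a finite family of intervals, the largest size of a disjoint subfamily equals the smallest size of a set that meets every member. Hence there is a set $\Xi_1$ of at most $N_1(x,y)$ points that meets all these sides. In the same way, a set $\Xi_2$ of at most $N_2(x,y):=N_L^{f(x,\cdot)}(y)$ points meets all the sides $J_R$.

Each of our rectangles contains a point of $\Xi_1\times\Xi_2$. Since they are disjoint,
\[
\sum_R\one_{E_L(R)}\le N_1N_2.
\]
Proposition~\ref{prop:one}(b) and Fubini's theorem give $\|N_k\|_{2m}\le C_mL^C|F|^{1/(2m)}$ for $k=1,2$. Item (a) follows from the Cauchy--Schwarz inequality.

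(b) If $(Q,Q')\in\mathcal C_L(R)$, then the product set
\[
(S'_{Q'}\cap LQ)\times(S_Q\cap LQ')
\]
lies in $E_L(R)$ and has measure greater than $L^{-4}|Q||Q'|$. It remains to average over $LMQ\times LM'Q'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:model}]
We may assume that $0<|F|<\infty$. Suppose that $(Q,Q')$ belongs to no $\mathcal C_L(R)$. Then it lies outside all $\mathcal A_L$ or outside all $\mathcal B_L$. Apply Proposition~\ref{prop:size} with $\Omega=Q\times Q'$ and $p>1/\theta$, and let $L\to\infty$. This shows that $z^R_{Q,Q'}=0$. Therefore
\[
\Sigma z^R\le\sum_{L\ge8}b_{R,L},\qquad b_{R,L}:=\Sigma\big(\one_{\mathcal C_{2L}(R)\setminus\mathcal C_L(R)}\,z^R\big).
\]
Set $B_L(p,q)=|F|^{-1/p}\|(b_{R,L})_R\|_{L^p(\ell^q)}$. We first show that, for some $\kappa=\kappa(X)$,
\begin{align}
B_L(q,q)&\le C_qL^{-\theta+\kappa/q},&&2\le q<\infty,\label{eq:gain}\\
B_L(p,q)&\le C_{p,q}L^{\kappa/q},&&1<p<\infty,\ \ 3\le q<\infty.\label{eq:loss}
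\end{align}

\noindent\textbf{Step 1: proof of \eqref{eq:gain}.} Let $\Omega_R$ be the union of the sets $Q\times Q'$ with $(Q,Q')\in\mathcal C_{2L}(R)$. By Proposition~\ref{prop:cross} and the $L^2$-boundedness of $\mathcal M$,
\[
\sum_R|\Omega_R|\le CL^{12}\sum_R|E_{2L}(R)|\le CL^C|F|.
\]
We have
\[
\one_{\mathcal C_{2L}\setminus\mathcal C_L}=\one_{\mathcal C_{2L}}\big(\one_{\mathcal A_L^c}+\one_{\mathcal A_L}\one_{\mathcal B_L^c}\big).
\]
Thus Lemma~\ref{lem:tri} and Proposition~\ref{prop:size} give $\|b_{R,L}\|_q\le C_qL^{-\theta+1/q}|\Omega_R|^{1/q}$. Summing the $q$th powers proves \eqref{eq:gain}.

\medskip
\noindent\textbf{Step 2: proof of \eqref{eq:loss}.} A system of molecules can be expanded as
\[
\psi_Q=\sum_{M\ge2}\zeta_Q^M,\qquad\zeta_Q^M=r_Q^{M/2}-r_Q^M,
\]
and $\zeta_Q^M$ is supported in $MQ$. Expand in this way the molecules associated with $W_R$ and $W_R'$. Let $(Q,Q')\in\mathcal C_{2L}(R)$. By Proposition~\ref{prop:cross}(b), the term of $z^R_{Q,Q'}$ with indices $M,M'$ is unchanged if $f$ is restricted to
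\[
O_R^{M,M'}=\big\{\mathcal M\one_{E_{2L}(R)}\ge((2L)^6MM')^{-1}\big\}.
\]
Make this restriction and remove the condition on $(Q,Q')$ by Lemma~\ref{lem:tri}. Then apply Proposition~\ref{prop:mol}(c), first in $y$ with $Y=\Rad(X)$ and then in $x$ with $Y=X$. We obtain
\[
\|(b_{R,L})_R\|_{L^p(\ell^q)}\le C_{p,q}\sum_{M,M'}\frac1{MM'}\Big\|\one_F\Big(\sum_R\one_{O_R^{M,M'}}\Big)^{1/q}\Big\|_p.
\]
Choose an integer $m\ge p/q$. By the Fefferman--Stein inequality and Proposition~\ref{prop:cross}(a),
\[
\Big\|\sum_R\one_{O_R^{M,M'}}\Big\|_m\le C(L^6MM')^2\Big\|\sum_R(\mathcal M\one_{E_{2L}(R)})^2\Big\|_m\le C_m(MM')^2L^C|F|^{1/m}.
\]
H\"older's inequality on $F$ gives
\[
B_L(p,q)\le C_{p,q}L^{C/q}\sum_{M,M'}(MM')^{-1+2/q},
\]
and the series converges because $q\ge3$.

\medskip
\noindent\textbf{Step 3: summation over $L$.} Put $p_1=(1+p_0)/2$ and $\eta_0=1-p_1/p_0\in(0,1/2)$. Let $q\ge6$.

If $p_0\le p\le q$, write $1/p=(1-\eta)/p_1+\eta/q$. Then $\eta\ge\eta_0$, and H\"older's inequality gives
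\[
B_L(p,q)\le B_L(p_1,q)^{1-\eta}B_L(q,q)^\eta.
\]
If $p>q$, the inequality $\|b\|_{\ell^q}\le\|b\|_{\ell^{q/2}}^{1/2}\|b\|_{\ell^p}^{1/2}$ gives
\[
B_L(p,q)\le B_L(p,q/2)^{1/2}B_L(p,p)^{1/2}.
\]
In both cases, \eqref{eq:gain} and \eqref{eq:loss} yield $B_L(p,q)\le C_{p,q}L^{-\eta_0\theta+2\kappa/q}$. This is summable over dyadic $L$ when $q\ge q_0:=\max\{6,4\kappa/(\eta_0\theta)\}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}
By monotone convergence, we may assume that $\mathcal R$ is finite. Let $p\ge p_0$ and $q\ge q_0$, and let $f$ be a step function with $\|f\|\le\one_F$. Fix $\tau>0$.

Apply Lemma~\ref{lem:red} in the first variable with $Y=X$, and then in the second variable with $Y=\Rad(X)$. This bounds $\|(S_{I_R^\tau\times J_R^\tau}f)_R\|_{L^p(\ell^q(X))}$ by one hundred terms of the form
\begin{equation}\label{eq:cont}
C_{p,q}\Big\|\Big(\sum_{\omega\in W_R}\sum_{\omega'\in W_R'}\e_\omega\e'_{\omega'}(T_\omega\otimes T_{\omega'})f\Big)_R\Big\|_{L^p(\ell^q(X))}.
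\end{equation}

Let $|Q||\omega|=1$ and $x=c(Q)+t|Q|\in Q$. Expanding the exponential in the Fourier inversion formula gives
\[
T_\omega g(x)=e^{itc(\omega)|Q|}\sum_{k\ge0}\frac{(it)^k}{k!}\,T_\omega^{\chi_k}g(c(Q)),\qquad\chi_k(\eta)=\eta^k\chi_0(\eta).
\]
The function $\chi_k$ is at most $C(1+k)^{10}$ times an admissible function. Insert this expansion in both variables in \eqref{eq:cont}. At a fixed point, the scalar factors from the first variable depend only on $\omega$, and those from the second only on $\omega'$. They can therefore be removed by two applications of the contraction principle. Theorem~\ref{thm:model} bounds \eqref{eq:cont} by
\[
C_{p,q}\sum_{k,l\ge0}\frac{(1+k)^{10}(1+l)^{10}}{k!\,l!}|F|^{1/p}.
\]
Letting $\tau\to0$ and using Fatou's lemma, we obtain
\begin{equation}\label{eq:restricted}
\|(S_Rf)_R\|_{L^p(\ell^q(X))}\le C_{p,q}|F|^{1/p}.
\end{equation}

Every $f$ with $\|f\|\le\one_F$ is an $L^p$-limit of step functions bounded by $1$ whose supports have measure at most $2|F|$. As each $S_R$ is bounded, \eqref{eq:restricted} extends to all such $f$. Decomposing a general $f$ according to the size of $\|f\|$, we conclude that $f\mapsto(S_Rf)_R$ maps $L^{p,1}(\R^2;X)$ into $L^p(\R^2;\ell^q(X))$ for every $p\ge p_0$, uniformly in $\mathcal R$. Real interpolation gives \eqref{eq:main} for $p>p_0$.

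Conversely, let $X$ be a Banach space that satisfies \eqref{eq:main}. Take the single rectangle $(0,1)^2$ and $f=g\otimes v$, where $v\ne0$ is a scalar Schwartz function with spectrum in $(0,1)$. Then $S_{(0,1)}$ is bounded on $L^p(\R;X)$. By dilation and a limit, so is the Riesz projection. Hence $X$ is UMD, by Bourgain's theorem \cite{Bo83}.
\end{proof}

\section{More than two frequency variables}\label{sec:high}

Let $q_1=\max\{3,q_0(X,2)\}$. For $q\ge q_1$, inequality \eqref{eq:main} holds with $p=q$. Testing it on $g\otimes v$ as above shows that, for each family $\mathcal I$ of disjoint intervals,
\begin{equation}\label{eq:oneD}
\sum_{I\in\mathcal I}\|S_Ig\|_{L^q(\R;X)}^q\le C_q\|g\|_{L^q(\R;X)}^q.
\end{equation}
We use \eqref{eq:oneD} in the last $d-2$ variables, after sorting the sides by the interval tree construction from computational geometry.

\begin{lemma}\label{lem:tree}
A list of $N$ bounded open intervals can be divided into at most $1+\log_2N$ classes, and each class into groups, so that:
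\begin{enumerate}[(a)]
\item the intervals in a group have a common point;
\item the unions of different groups in the same class are disjoint intervals.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $t$ be a median of the midpoints. The intervals that contain $t$ form one class with a single group. At most $N/2$ of the others lie to the left of $t$, and at most $N/2$ to the right. Apply induction to each side, and merge the classes with the same number.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:high}}

\begin{proof}
(a) For $j=3,\dots,d$, apply Lemma~\ref{lem:tree} to the list of $j$th sides of the rectangles. This splits $\mathcal R$ into at most $(1+\log_2N)^{d-2}$ subfamilies, in each of which the class is fixed in every one of these directions. It suffices to bound the sum over one such subfamily by $C_{q,d}\|f\|_q^q$.

Choose a group in each direction $j\ge3$, let $H_j$ be its union, and set $H=\R^2\times H_3\times\dots\times H_d$. Iteration of \eqref{eq:oneD} gives
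\[
\sum_H\|S_Hf\|_q^q\le C_{q,d}\|f\|_q^q.
\]
Let $\mathcal R_H$ be the set of rectangles whose sides belong to the chosen groups. Their projections onto the last $d-2$ coordinates have a common point. Therefore their projections $\pi R$ onto the first two coordinates are disjoint. Moreover, $S_R=S_RS_{\pi R\times\R^{d-2}}S_H$, and the operators $S_R$ are uniformly bounded on $L^q(\R^d;X)$. By Theorem~\ref{thm:main} and Fubini's theorem,
\[
\sum_{R\in\mathcal R_H}\|S_Rf\|_q^q\le C_{q,d}\sum_{R\in\mathcal R_H}\|S_{\pi R\times\R^{d-2}}S_Hf\|_q^q\le C_{q,d}\|S_Hf\|_q^q.
\]
Summing over $H$ proves (a).

(b) We may assume that $\mathcal R$ is finite. Let $q=\max\{p,q_1\}$, and apply (a) to the $n$ rectangles with the largest values of $\|S_Rf\|_q$. The $n$th largest value is at most
\[
C_{q,d}\big(n^{-1}(\log2n)^{d-2}\big)^{1/q}\|f\|_q.
\]
Thus $f\mapsto(S_Rf)_R$ maps $L^q(\R^d;X)$ into $\ell^{2q}(L^q(\R^d;X))$, uniformly in $\mathcal R$. If $p=q$, this is the claim.

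If $p<q$, put $p_1=(1+p)/2$. The same map is uniformly bounded from $L^{p_1}(\R^d;X)$ into $\ell^\infty(L^{p_1}(\R^d;X))$. Complex interpolation gives the claim with $r=2q/\eta$, where $1/p=(1-\eta)/p_1+\eta/q$.
\end{proof}

\appendix
\section*{Appendix}

\section{Proof of Lemma~\ref{lem:small}}\label{app:small}

We may assume that the index set is finite. For a family of sets $A=(A_i)$, write $N(A)=\|\sum\e_i\one_{A_i}y_i\|_p$. This quantity increases with the sets.

\medskip
\noindent\textbf{Step 1: a gain for each $p$.} Put $A_i^0=A_i$. Let $A_i^{n+1}$ be the union of the maximal intervals $K$ of the grid with $|K\cap A_i^n|>|K|/4$. Then $A_i^n\subset A_i^{n+1}$ up to a null set, and $|A_i^{n+1}|\le4|A_i^n|$. By induction, $A_i^n\subset K_i$ as long as $4^n\delta\le1$.

Each maximal interval satisfies $|K\cap A_i^n|\le|K|/2$, so $\one_K\le2E_K\one_{K\setminus A_i^n}$. For fixed $i$ these intervals are disjoint. Stein's inequality, with signs indexed by $(i,K)$, gives
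\[
N(A^{n+1})\le C_{Y,p}N(A^{n+1}\setminus A^n).
\]
Let $t<\infty$ be a cotype of $L^p(Y)$. For fixed $i$, the sets $A_i^{n+j+1}\setminus A_i^{n+j}$ are disjoint. Hence, for each $k\ge1$,
\[
kN(A^n)^t\le C_{Y,p}\sum_{j=0}^{k-1}N(A^{n+j+1}\setminus A^{n+j})^t\le C_{Y,p}N(A^{n+k})^t.
\]
Choose $k=k(Y,p)$ so that $N(A^n)\le N(A^{n+k})/2$ for all $n$. Iterating for as long as $4^n\delta\le1$ proves the estimate with $\theta(Y,p)=1/(2k)$.

\medskip
\noindent\textbf{Step 2: uniformity for $p<2$.} Let $\gamma=\theta(Y,2)$, and put
\[
\sigma(x)=\|(\one_{K_i}(x)y_i)\|_{\Rad},\qquad\sigma_A(x)=\|(\one_{A_i}(x)y_i)\|_{\Rad}.
\]
Fix $\lambda>0$. Outside $\{\sigma>\lambda\}$, only the indices with $K_i\not\subset\{\sigma>\lambda\}$ contribute to $\sigma_A$. The function $\sigma$ formed with these indices alone is at most $\min\{\sigma,\lambda\}$. Indeed, the smallest of these intervals that contains a given point also contains a point where $\sigma\le\lambda$. The case $p=2$ therefore gives
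\[
|\{\sigma_A>\delta^\gamma\lambda\}|\le|\{\sigma>\lambda\}|+C_Y\lambda^{-2}\int\min\{\sigma,\lambda\}^2.
\]
Multiplying by $\lambda^{p-1}$ and integrating in $\lambda$, we get $\|\sigma_A\|_p\le C_{Y,p}\delta^\gamma\|\sigma\|_p$. \qed

\section{Proof of Proposition~\ref{prop:mol}}\label{app:mol}

\noindent\textbf{Step 1: compactly supported pieces.} Fix $0\le\beta\in C_c^\infty(-1/2,1/2)$ with $\beta=1$ on $[-1/4,1/4]$. For $\nu\ge0$, put
\[
\beta_\nu(x)=\beta\Big(\frac{x-c(Q)}{2^\nu|Q|}\Big),\qquad\Psi_\nu=\beta_\nu\Big(\psi_Q-\frac{\int\psi_Q\beta_\nu}{\int\beta_\nu}\Big),\qquad\Psi_{-1}=0.
\]
Since $\int\psi_Q=0$, we have $|\int\psi_Q\beta_\nu|\le C2^{-9\nu}$. The functions $\psi_{Q,\nu}=\Psi_\nu-\Psi_{\nu-1}$ add up to $\psi_Q$. Each has mean zero, is supported in $2^\nu Q$, and satisfies $\|\psi_{Q,\nu}'\|_\infty\le C2^{-10\nu}|Q|^{-2}$.

Choose a grid index $\alpha(Q,\nu)$ and an interval $K=K(Q,\nu)$ of that grid with $2^\nu Q\subset K$ and $|K|\le6\cdot2^\nu|Q|$. These choices do not depend on the molecules. For $j\ge0$, let $\Delta_K^j$ be the projection onto the Haar functions of the subintervals of $K$ of length $2^{-j}|K|$. Then
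\[
\psi_Q=\sum_{\nu,j\ge0}\psi_{Q,\nu,j},\qquad\psi_{Q,\nu,j}:=\Delta_K^j\psi_{Q,\nu},\qquad|\psi_{Q,\nu,j}|\le C2^{-j-8\nu}|K|^{-1}\one_K.
\]

\medskip
\noindent\textbf{Step 2: the estimate for one piece.} Fix $\nu$ and $j$. Each $K$ is associated with at most $C2^\nu$ intervals $Q$. Split $\D$ into at most $C2^\nu$ classes, on each of which the grid is fixed and $Q\mapsto K$ is injective. We have
\[
\one_K\langle g,\psi_{Q,\nu,j}\rangle=E_K\big(|K|\psi_{Q,\nu,j}\,\Delta_K^jg\big).
\]
On each class, use $\one_Q\le\one_K$, Stein's inequality, the contraction principle and the unconditionality of the Haar decomposition, in this order. Summing over the classes gives
\begin{equation}\label{eq:piece}
\Big\|\sum_Q\e_Q\one_Q\langle g,\psi_{Q,\nu,j}\rangle\Big\|_p\le C_{Y,p}2^{-j-7\nu}\|g\|_p.
\end{equation}
The molecules enter only through the contraction principle. Since $\Rad(\ell^q(Y))=\ell^q(\Rad(Y))$ with equivalent norms, that principle can be applied separately in each coordinate. Hence \eqref{eq:piece} also holds in the setting of item (c).

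\medskip
\noindent\textbf{Step 3: regrouping.} Let $\psi_Q^{\alpha,L}$ be the sum of the functions $\psi_{Q,\nu,j}$ with
\[
\alpha(Q,\nu)=\alpha,\qquad12\cdot2^\nu\le L,\qquad2^j\le L.
\]
Let $r_Q^L$ be the sum of those with $12\cdot2^\nu>L$ or $2^j>L$. Then $r_Q^1=\psi_Q$. Item (a) holds because $Q\subset K(Q,\nu)\subset12\cdot2^\nu Q$. Items (b) and (c) follow by summing \eqref{eq:piece}. \qed

\end{document}
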